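\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
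\newcommand{\se}{\mathsf{e}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\ddc}{\mathrm{dd^c}}
\DeclareMathOperator{\am}{am}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dev}{dev}

\begin{document}

\title{The limiting spectral distribution of random uniform hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For fixed $k\ge3$ and $0<p<1$, we prove that the $n(k-1)^{n-1}$ eigenvalues of the adjacency tensor of the Erd\H{o}s--R\'enyi $k$-uniform hypergraph, counted with algebraic multiplicity and suitably scaled, have an almost sure limiting distribution. The limit is an explicit rotation-invariant law on a disc, and it is the same for all bounded i.i.d.\ real edge weights. We also show that isolated eigenvectors of local intersection multiplicity one account for all but a vanishing fraction of the total algebraic multiplicity, and we determine the distribution of the moduli of their entries.
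\end{abstract}

\maketitle

\section{Introduction}

Let $\cA=(a_{i_1\cdots i_k})$ be a complex tensor of order $k$ and dimension $n$, and write $d=k-1$. For $\bx\in\CC^n$, let $\cA\bx^{d}$ be the vector with entries $\sum_{i_2,\ldots,i_k}a_{ii_2\cdots i_k}x_{i_2}\cdots x_{i_k}$, and let $\bx^{[d]}=(x_1^d,\ldots,x_n^d)^{\rm T}$.

\begin{definition}[\cite{Lim05,Qi05}]
An \emph{eigenpair} of $\cA$ is a point $(\lambda,\bx)\in\CC\times\PP^{n-1}$ with $\cA\bx^{d}=\lambda\bx^{[d]}$. Its components are an \emph{eigenvalue} and an \emph{eigenvector}.
\end{definition}

The resultant of the system $\lambda\bx^{[d]}-\cA\bx^d$ is the \emph{characteristic polynomial} of $\cA$. It is monic in $\lambda$ of degree
\[
D=n(k-1)^{n-1},
\]
and its roots are the eigenvalues. Its order of vanishing at $\lambda$ is the \emph{algebraic multiplicity} $\am(\lambda,\cA)$. The eigenvectors belonging to $\lambda$ form the \emph{projective eigenvariety} $\VV_\lambda(\cA)$.

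We call an eigenpair \emph{nondegenerate} if the Jacobian matrix of the $n$ equations, taken with respect to $\lambda$ and $n-1$ affine coordinates of $\bx$, is nonsingular there. Let $\VV^\circ_\lambda(\cA)$ be the set of those $\bx$ for which $(\lambda,\bx)$ is a nondegenerate eigenpair. These are isolated points of $\VV_\lambda(\cA)$ of local intersection multiplicity one.

The \emph{adjacency tensor} $\cA(H)$ of a $k$-uniform hypergraph $H$ on $[n]$ has entry $1/d!$ at each position that lists an edge, and $0$ elsewhere \cite{CD12}. Its algebraic multiplicities have recently been related to its eigenvarieties. Zheng \cite{Zheng26} proved Fan's conjecture \cite{Fan26} that $\am(\rho,\cA(H))=|\VV_\rho(\cA(H))|$ for the spectral radius $\rho$ of a connected hypergraph, by showing that the eigenpairs at $\rho$ are nondegenerate. Do\u{g}an, Tsigaridas and Zafeirakopoulos proved a strong form of the following inequality, conjectured by Hu and Ye \cite{HY16}.

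\begin{theorem}[\cite{DTZ26}]\label{HY}
If $E_1,\ldots,E_r$ are the irreducible components of the affine cone over $\VV_\lambda(\cA)$, then $\am(\lambda,\cA)\ge\sum_i\dim(E_i)\,d^{\dim(E_i)-1}$. In particular, $\am(\lambda,\cA)\ge|\VV^\circ_\lambda(\cA)|$.
\end{theorem}

These results concern one eigenvalue at a time. They do not say where the $D$ eigenvalues of a typical hypergraph lie, or whether the behaviour found at $\rho$ is typical of them. Let $H_k(n,p)$ be the random hypergraph in which the $k$-subsets of $[n]$ are edges independently with probability $p$. For $k=2$, its spectrum is described by Wigner's semicircle law. Cooper raised the corresponding problem for hypergraphs.

\begin{problem}[\cite{Cooper20}]\label{prob}
Describe asymptotically the eigenvalues of $\cA(H_k(n,p))$ for $k\ge3$.
\end{problem}

Cooper \cite{Cooper20} bounded the spectral radius of the centered tensor by $O(n^{d/2}\sqrt{\log n})$, and Liu and Bu \cite{LB26} showed that its order is $n^{d/2}$ for even $k$. Eigenvalue distributions are known for several related objects. These include matrices attached to random hypergraphs \cite{MPT24}, a measure defined by trace invariants \cite{Bonnin24,Gurau20}, a polynomial defined by a Grassmann integral \cite{DLST25}, and the equation $\cA\bx^d=\lambda\bx$ for Gaussian tensors \cite{BrB16,MS24}. To our knowledge, no limit law was known for the roots of the characteristic polynomial above, even for Gaussian entries.

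In this paper, we answer Problem~\ref{prob} by determining the limiting distribution. Let $s_k=\Gamma(1+1/d)^d$. For $0\le s\le s_k$, define $a(s)\ge0$ by
\begin{equation}\label{defa}
\int_0^\infty \ee^{-su^{d}-a(s)u}\dif u=1.
\end{equation}
The function $a$ decreases continuously from $a(0)=1$ to $a(s_k)=0$, and it is smooth on $(0,s_k)$. Let $\mu_k$ be the rotation-invariant probability measure on $\CC$ with
\[
\mu_k\{\lambda:|\lambda|^2\le s\}=1-a(s),\qquad 0\le s\le s_k .
\]

We allow general weights. Let $\xi_e$, indexed by the $k$-subsets $e$ of $[n]$, be independent copies of a fixed bounded real random variable of mean $0$ and variance $1$. Let $\mathfrak m$ be a fixed real number. Let $\cA_n$ have entry $(\mathfrak m+\xi_e)/d!$ at each position that lists $e$, and $0$ at positions with a repeated index. Put $N=(n^d/d!)^{1/2}$. Almost sure statements below hold for every coupling of the tensors $\cA_n$.

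\begin{theorem}\label{thm1}
Let $k\ge3$. Almost surely, the probability measure that puts mass $\am(\lambda,\cA_n)/D$ at $\lambda/N$ for each eigenvalue $\lambda$ converges weakly to $\mu_k$. In particular, for fixed $0<p<1$, the eigenvalues of $\cA(H_k(n,p))$ divided by
\[
\sqrt{p(1-p)\,n^{k-1}/(k-1)!}
\]
have limiting distribution $\mu_k$ almost surely.
\end{theorem}

For $k=3$, the limit is supported on the disc of radius $\sqrt\pi/2$. For $k=2$, formula \eqref{defa} would give the uniform law on the unit disc. Thus real symmetric tensors of order at least three obey an analogue of the circular law rather than of the semicircle law.

For $|\lambda|^2=s<s_k$ and $\|\bx\|^2=n$, put
\[
\dev(\lambda,\bx)=\sup_{u\ge0}\Big|\tfrac1n\#\{i:|x_i|^2>u\}-\ee^{-su^d-a(s)u}\Big|.
\]

\begin{theorem}\label{thm2}
Let $k\ge3$. The following statements hold almost surely.
\begin{enumerate}
\item[{\rm(1)}] $\sum_\lambda\big(\am(\lambda,\cA_n)-|\VV_\lambda^\circ(\cA_n)|\big)=o(D)$, and $\max_\lambda\am(\lambda,\cA_n)=o(D)$.
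\item[{\rm(2)}] For every $\eta>0$, all but $o(D)$ nondegenerate eigenpairs $(\lambda,\bx)$ of $N^{-1}\cA_n$ satisfy $|\lambda|^2<s_k$ and $\dev(\lambda,\bx)\le\eta$.
\end{enumerate}
\end{theorem}

Since there are exactly $D$ eigenvalues, it is enough to bound from below the number of nondegenerate eigenpairs in each region. We do this by integrating $\log\|F\|^2$, where $F$ is the system of eigenvalue equations, against $n$ probability measures on $\PP^{n-1}$. These integrals replace the logarithms of singular values in the proof of the circular law \cite{TV10}; similar integrals express the resultant in \cite{BB07}. We can estimate the measures only on a set of well-behaved vectors. To show that this set carries almost all of their mass, we deform $F$ to a complex Gaussian system and prove that almost no mass crosses its boundary.

The first moment estimates follow the Kac--Rice method for random landscapes \cite{ABC13,BBM22,KK21}. The nonresonance condition in Section~\ref{sec3} is in the spirit of \cite{RV08}.

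\section{Preliminaries}

From now on $d\ge2$. We write $\langle\by,\bx\rangle=\sum\bar y_ix_i$ and $\bx^e=\prod_{i\in e}x_i$, and $\one$ is the all-ones vector. Euclidean and operator norms are denoted by $\|\cdot\|$, and the distance from a real number $u$ to $\ZZ$ by $|u|_\ZZ$. The $j$th elementary symmetric function is $\se_j$; for a matrix, it is applied to the eigenvalues. A complex Gaussian of variance $v$ has density $(\pi v)^{-1}\ee^{-|z|^2/v}$, and it is standard if $v=1$.

Put $\ddc=\frac{\ii}{2\pi}\partial\bar\partial$. Let $F(\lambda,\bx)$ be a polynomial map to $\CC^n$, homogeneous of degree $d$ in $\bx$, with zero set $\mathcal Z\subset\CC\times\PP^{n-1}$. Outside $\mathcal Z$, define
\begin{equation}\label{forms}
\omega=\ddc\log\|\bx\|^{2d},\qquad\omega_F=\ddc\log\|F\|^2,\qquad\psi=\log\frac{n^{d-1}\|F\|^2}{\|\bx\|^{2d}}.
\end{equation}
Both forms are semipositive, and $\omega_F-\omega=\ddc\psi$. We use the following version of the Bochner--Martinelli formula.

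\begin{theorem}[{\cite{GK73}, \cite[Chapter III]{Demailly}}]\label{BM}
Suppose that all points of $\mathcal Z$ are nondegenerate. For $0\le j\le n-1$, the form $\psi\,\omega_F^j$ is locally integrable, and
\[
\ddc(\psi\,\omega_F^j)=\omega_F^{j+1}-\omega\wedge\omega_F^j
\]
as currents. Here $\omega_F^n$ stands for the sum of the unit masses at the points of $\mathcal Z$.
\end{theorem}

The next statement combines Talagrand's inequality with Gaussian concentration.

\begin{theorem}[\cite{Ledoux01}]\label{conc}
Let $\Phi$ be a convex $L$-Lipschitz function of independent real variables, each standard Gaussian or bounded by a fixed constant. Then $\Pr(|\Phi-\EE\Phi|\ge u)\le C\ee^{-cu^2/L^2}$.
\end{theorem}

Hoeffding's inequality and a union bound over nets give the following standard estimate.

\begin{theorem}[\cite{TS14}]\label{norm}
Suppose that a tensor of order $k$ and dimension $n$ has independent, centered, uniformly subgaussian entries. With probability at least $1-\ee^{-2n}$, its multilinear form is bounded by $C\sqrt n$ on unit vectors of $\CC^n$.
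\end{theorem}

We also need two computations. The first uses the familiar method of anticommuting variables.

\begin{lemma}\label{elliptic}
Let $0<\delta\le1/2$ and $|\varrho|\le2\delta$. Let $X$ be a complex $n\times n$ matrix with centered, jointly Gaussian entries such that
\[
\EE X_{ij}\bar X_{i'j'}=\delta_{ii'}\delta_{jj'}/n,\qquad\EE X_{ij}X_{i'j'}=\varrho\,\delta_{ij'}\delta_{ji'}/n .
\]
Let $h,W$ be independent complex Gaussians of variances $1/n$ and $8\delta/n$. For $Z=\diag(z_1,\ldots,z_n)$ and $\kappa\ge0$,
\[
\EE\det\big((Z-X)(Z-X)^*+\kappa^2\big)\le\sqrt2\,\EE\prod_i\big(|z_i+W|^2+|\kappa+h|^2\big).
\]
\end{lemma}

\begin{proof}
The determinant is the Berezin integral of
\[
\exp\big(\kappa\bar uu+\kappa\bar vv+\bar u(Z-X)v-\bar v(Z-X)^*u\big)
\]
over anticommuting vectors $\bar u,u,\bar v,v$. Averaging over $X$ multiplies the integrand for $X=0$ by
\[
\exp\Big(\frac{(\bar uu)(\bar vv)}n-\frac{\varrho(\bar uv)^2}{2n}-\frac{\bar\varrho(\bar vu)^2}{2n}\Big)=\EE\exp\big(h\bar uu+\bar h\bar vv+w\bar uv-\overline{w'}\bar vu\big).
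\]
Here $w,w'$ are independent copies of $\ii g\sqrt{\varrho/n}$, with $g$ a real standard Gaussian. Hence the expected determinant equals
\[
\EE\prod_i\big((z_i+w)\overline{(z_i+w')}+|\kappa+h|^2\big).
\]
By the Cauchy--Schwarz inequality, applied to each factor and then to the expectation, this is at most $\EE\prod_i(|z_i+w|^2+|\kappa+h|^2)$.

The last product is a sum of terms $|P(w)|^2$ with $P$ a polynomial. Since the powers of $W$ are orthogonal, $|P(w)|^2\le\ee^{n|w|^2/(8\delta)}\EE|P(W)|^2$. Finally, $\EE\,\ee^{n|w|^2/(8\delta)}\le\EE\,\ee^{g^2/4}=\sqrt2$.
\end{proof}

For $0<s<s_k$ and $0<\tau<1$, there is a unique $\theta\in(0,1)$ with
\begin{equation}\label{saddle}
1-\tau=(1-\theta)\,a(\theta s).
\end{equation}
We set $r(\tau,s)=\tau(1-\theta)/\theta$. Area measure on $\CC$ is denoted by $\mathrm dA$.

\begin{lemma}\label{potential}
We have $1-\tau\le r(\tau,s)\le C$, with $C$ depending only on $k$. If $f$ is smooth and compactly supported in $\{0<|\lambda|^2<s_k\}$, then
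\[
\frac1{4\pi}\int\Delta f(\lambda)\int_0^1\log r(\tau,|\lambda|^2)\dif\tau\dif A=\int f\dif\mu_k .
\]
\end{lemma}

\begin{proof}
Using $\ee^{-su^d}\ge1-su^d$ in \eqref{defa}, we get $1-a(s)\le Cs$. Since $\tau-\theta=(1-\theta)(1-a(\theta s))$, it follows that $\theta\le\tau\le C\theta$. This gives the bounds on $r$.

Now regard $\tau$ as a function of $\theta$, and use $\int_0^1\log\frac{1-\theta}\theta\dif\theta=0$. Integration by parts gives
\[
L(s):=\int_0^1\log r\dif\tau=-1+\int_0^1\log\frac{1-\theta}{\theta}\dif(\tau-\theta)=-1+\int_0^s\frac{1-a(v)}{v}\dif v .
\]
Thus $\frac1{4\pi}\Delta L(|\lambda|^2)=\frac1\pi(sL')'=-a'(s)/\pi$, which is the density of $\mu_k$.
\end{proof}

\section{Estimates for the eigenvalue equations}\label{sec3}

Fix $\tau_0\in(0,1/4)$ and an annulus $\Lambda=\{s'\le|\lambda|^2\le s''\}$ with $0<s'<s''<s_k$. Throughout, $\lambda\in\Lambda$, $s=|\lambda|^2$, and $n$ is large. Positive constants $c,C$ may depend on $k$, $\mathfrak m$, the law of $\xi_e$, $\Lambda$ and $\tau_0$. Put
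\[
\delta=n^{-1/30},\qquad\varepsilon=\ee^{-n\delta}.
\]
Note that $\sqrt n\,\delta^{-9}\le n\delta^3$ and $\varepsilon^{-C}=\ee^{o(n)}$. Let $\sigma$ be the uniform probability measure on $\Sph=\{\bx\in\CC^n:\|\bx\|^2=n\}$. Functions on $\PP^{n-1}$ are regarded as functions on $\Sph$.

\subsection{The deformation}
Let $g_{i_1\cdots i_k}$ be independent standard complex Gaussians, independent of the $\xi_e$. For $0\le t\le\pi/2$, define
\begin{gather*}
T(\bx)=N^{-1}\nabla\sum_e\xi_e\bx^e,\qquad E_t(\bx)=\mathfrak m\cos t\;N^{-1}\nabla\se_k(\bx),\\
G(\bx)_i=n^{-d/2}\sum_{i_2,\ldots,i_k} g_{ii_2\cdots i_k}x_{i_2}\cdots x_{i_k},\\
F=F_t(\lambda,\bx)=\lambda\bx^{[d]}-E_t(\bx)-\cos t\;T(\bx)-\sin t\;G(\bx).
\end{gather*}
The zeros of $F_0$ are the eigenpairs of $N^{-1}\cA_n$. On $\Sph$, we have $\psi=\log(\|F\|^2/n)$.

For $\bx\in\Sph$, put $z_i=\sqrt d\,\lambda x_i^{d-1}$ and $Z=\diag(z_i)$. Let $X$ be $d^{-1/2}$ times the Jacobian matrix of $\cos t\,T+\sin t\,G$. Let $M$ be the $n\times n$ matrix, in an orthonormal basis of $\bx^\perp\times\CC$, of the map
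\[
(\by,\lambda')\mapsto d^{-1/2}\Big(\frac{\partial F}{\partial\bx}\by+n^{-1/2}\lambda'\bx^{[d]}\Big).
\]
For $0\le j\le n-1$, set
\begin{equation}\label{rho}
\rho_j=\binom nj^{-1}\Big(\frac n{\|F\|^2}\Big)^j\se_j(MM^*).
\end{equation}
We will use the inequality $\se_j(MM^*)\le\kappa^{-2(n-j)}\det(MM^*+\kappa^2)$, valid for $\kappa>0$.

By Theorem~\ref{norm}, there is an event $\Omega_0$ of probability at least $1-\ee^{-n}$ on which
\[
\|T(\bx)\|+\|G(\bx)\|\le C_1\sqrt n,\qquad\|X\|\le C_1
\]
for all $\bx\in\Sph$ and all $t$, and on which all $|g_{i_1\cdots i_k}|\le n$.

We next define the well-behaved vectors. Let $\mm(\bx)=(m_0,\ldots,m_{2d})$, where
\[
m_0=\frac1n\sum_i\bar x_ix_i^d,\qquad m_\ell=\frac1n\sum_ix_i^\ell\quad(1\le\ell\le2d).
\]
Put $\zeta_t=\mathfrak m\cos t\,N^{-1}\se_d(\bx)$ and $Q_t=\|\bx^{[d]}\|^2/n+|\zeta_t|^2$. Split $[n]$ into sets $V_1,V_2$ of size at least $\lfloor n/2\rfloor$. We call $\bx$ \emph{$c$-nonresonant} if
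\begin{equation}\label{NR}
\sum_{i\in V}|\re(qx_i)|_\ZZ^2\ge cn\min(|q|^2,1)\qquad(V\in\{V_1,V_2\},\ q\in\CC,\ |q|\le\varepsilon^{-5}).
\end{equation}
Constants $K$ and $c_0$ will be chosen in Lemmas~\ref{crude} and~\ref{integral}, independently of each other. For $t<\pi/2$, define
\[
\cR_t=\{\bx\in\Sph:Q_t\le2K,\ \|\mm\|\le2\delta,\ \bx\text{ is $c_0$-nonresonant}\}.
\]
At the Gaussian endpoint, put $\cR_{\pi/2}=\{\bx\in\Sph:Q_{\pi/2}\le2K\}$. On each $\cR_t$, we have $\sum|x_i|^\ell\le Cn$ for $0\le\ell\le2d$. In particular, $\max|x_i|\le Cn^{1/4}$.

\begin{lemma}\label{mean}
Suppose that $\bx\in\cR_t$, or that $t=\pi/2$ and $\bx\in\Sph$. Then $\|E_t(\bx)-\zeta_t\one\|\le C$. Moreover, there is a matrix $Y$ of Hilbert--Schmidt norm at most $C$ such that, on $\Omega_0$,
\[
\det(MM^*+\kappa^2)\le n^C\det\big((Z-X-Y)(Z-X-Y)^*+\kappa^2\big)\qquad(\kappa\ge\delta^3).
\]
\end{lemma}

\begin{proof}
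Suppose first that $t<\pi/2$. Write $\se_k$ as a polynomial in the power sums $p_1,\ldots,p_k$, so that $\partial\se_k/\partial p_\ell=(-1)^{\ell-1}\se_{k-\ell}/\ell$. Then
\[
\nabla\se_k=\sum_{\ell=1}^k(-1)^{\ell-1}\se_{k-\ell}\,\bx^{[\ell-1]}.
\]
The Hessian of $\se_k$ is the sum of $\sum_{\ell\ge2}(-1)^{\ell-1}(\ell-1)\se_{k-\ell}\diag(\bx^{[\ell-2]})$ and a matrix of rank at most $k$.

Put $u=1+|p_1|/\sqrt n$. Since $|p_\ell|\le Cn$, we have $|\se_j|\le Cn^{j/2}u^j$ and $|\se_d-p_1^d/d!|\le Cn^{d/2}u^{d-2}$. The bound on $\zeta_t$ therefore gives $|\mathfrak m\cos t|\,u^d\le C$. Hence $|\mathfrak m\cos t|N^{-1}|\se_j|\le Cn^{-1/2}$ for $j<d$. This proves the first claim. It also shows that $d^{-1/2}\partial E_t/\partial\bx$ is the sum of a matrix $Y$ as stated and a matrix of rank at most $k$. If $t=\pi/2$, then $E_t=0$, and we take $Y=0$.

In both cases, $MM^*$ and $(Z-X-Y)(Z-X-Y)^*$ have norm at most $n^C$, and their difference has rank at most $2k+2$. The second claim follows by interlacing.
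\end{proof}

\begin{lemma}\label{crude}
There are constants $R\ge1$ and $K$ with the following property. On $\Omega_0$, for $t,\bx$ as in Lemma~\ref{mean} and $j\ge\tau_0n$,
\[
Q_t\ge K\ \Longrightarrow\ \|F\|^2\ge Rn\ \Longrightarrow\ \rho_j\le2^{-n}.
\]
\end{lemma}

\begin{proof}
Apply Hadamard's inequality to the right side in Lemma~\ref{mean}, and use $\prod(1+|x_i|^2)\le2^n$. This gives $\det(MM^*+1)\le C(K)n^CC_0^n$, where $C_0$ does not depend on $K$. The second implication follows if $C_0R^{-\tau_0}\le1/4$.

Next, $\|F\|\ge\|\lambda\bx^{[d]}-\zeta_t\one\|-C_1\sqrt n-C(K)$. Since $|m_d|\le2\delta$ or $\zeta_t=0$, we have $\|\lambda\bx^{[d]}-\zeta_t\one\|^2\ge\min(s',1)nQ_t-C(K)n\delta$. So the first implication holds for a sufficiently large $K$.
\end{proof}

Fix these constants, and put $\theta_0=\tau_0/(R+\tau_0)$ and $\kappa_0=(R/\tau_0)^{1/2}$.

\subsection{The density of $F$}
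For $\by\in\CC^n$, let
\[
b_e(\by)=\re\sum_{i\in e}\bar y_i\,\bx^{e\setminus\{i\}},
\]
so that $\re\langle\by,T(\bx)\rangle=N^{-1}\sum_e\xi_eb_e(\by)$.

Let $\widetilde T$ be the gradient of $(kn^d)^{-1/2}\sum\tilde g_{i_1\cdots i_k}x_{i_1}\cdots x_{i_k}$, where the $\tilde g_{i_1\cdots i_k}$ are independent real standard Gaussians. Its covariances are derivatives of the kernel $(\sum x_ix_i')^k/(kn^d)$. The tuples with distinct entries give a field with the same covariances as $T$. On $\cR_t$, the other tuples contribute at most $Cn^{-1}\sum|y_i|^2(1+|x_i|^2)$ to $\EE|\langle\by,\widetilde T\rangle|^2$. Hence, for $\bx\in\cR_t$,
\begin{equation}\label{second}
\begin{aligned}
\frac2{N^2}\sum_eb_e(\by)^2={}&\|\by\|^2+\frac dn\Big|\sum_i y_ix_i\Big|^2\\
&+\re\Big(m_2^d\sum_i\bar y_i^2+\frac dnm_2^{d-1}\langle\by,\bx\rangle^2\Big)+O(n^{-1/2}\|\by\|^2).
\end{aligned}
\end{equation}
Since $\sum|x_i|^4\le Cn$, we also have
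\begin{equation}\label{fourth}
N^{-4}\sum_eb_e(\by)^4\le Cn^{-d}\|\by\|^4 .
\end{equation}

The following lemma is what allows the weights to be discrete.

\begin{lemma}\label{dioph}
If $t<\pi/2$, $\bx\in\cR_t$ and $\|\by\|\le\varepsilon^{-2}$, then
\[
\sum_e|b_e(\by)|_\ZZ^2\ge cn^d\min(\|\by\|^2,1).
\]
\end{lemma}

\begin{proof}
Write $b_e=b_e(\by)$, and let $\beta_e$ be $b_e$ minus a nearest integer. Let $\eta>0$ be a small constant; the other constants in this proof do not depend on it. We may assume that $\sum\beta_e^2\le\eta^4n^d$.

Call a $d$-set $f$ \emph{good} if $\sum_{i\notin f}\beta_{f\cup\{i\}}^2\le\eta^2$ and $|\bx^f|^2\le1/\eta$. At most $C\eta n^d$ sets are not good. We will show that $b_e=\beta_e$ whenever $e$ contains a good set. By the Cauchy--Schwarz inequality, the other sets $e$ contribute at most
\[
k\|\by\|^2\sum_{f\text{ not good}}|\bx^f|^2\le C\eta^{1/2}n^d\|\by\|^2
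\]
to $\sum b_e^2$. As $\sum b_e^2\ge cn^d\|\by\|^2$ by \eqref{second}, the lemma will follow.

Fix a good set $f$ and $i\notin f$. Put $V'=V_1\setminus(f\cup\{i\})$ and $V''=V_2\setminus\{i\}$. Since $|x_l|^2\le C\sqrt n$, inequality \eqref{NR} holds for $V'$ and $V''$ with constant $c_0/2$. For a real vector $\bu$ supported on $V'\cup\{i\}$, put $x(\bu)=\sum u_lx_l$ and $y(\bu)=\sum u_l\bar y_l$. If $g=f$ or $g$ is a $d$-subset of $V''$, put
\[
\beta_g(\bu)=\sum_lu_l\beta_{g\cup\{l\}},\qquad b_g(\bu)=\sum_lu_lb_{g\cup\{l\}}=\re\big(y(\bu)\bx^g+x(\bu)\gamma_g\big).
\]
Here $\gamma_g=\sum_{l\in g}\bar y_l\bx^{g\setminus\{l\}}$ has modulus at most $n^C\varepsilon^{-2}$. For integer vectors $\bu$, the difference $b_g(\bu)-\beta_g(\bu)$ is an integer. Define a seminorm by
\[
\cN(\bu)^2=n^{-d}\sum_{g\subset V''}\beta_g(\bu)^2 .
\]
The coordinate vectors $\one_l$ satisfy $\sum_l\cN(\one_l)^2\le\eta^4$.

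\emph{Step 1. If $\bu$ has integer entries of modulus at most $2$, $|x(\bu)|\le3\varepsilon^3$ and $\cN(\bu)\le4\eta$, then $|b_f(\bu)|<1/2$.}

The hypotheses give $n^{-d}\sum_{g\subset V''}|\re(y(\bu)\bx^g)|_\ZZ^2\le C\eta^2$. By \eqref{NR} with $q=1$ and by $\|\bx\|^2=n$, at least $cn$ indices $l\in V''$ satisfy $c\le|x_l|\le C$. For each $(d-1)$-set $g'$ of such indices, apply \eqref{NR} with $q=y(\bu)\bx^{g'}$, discarding the indices in $g'$. Summing over $g'$ gives
\[
n^{-d}\sum_{g\subset V''}|\re(y(\bu)\bx^g)|_\ZZ^2\ge c\min(|y(\bu)|^2,1).
\]
Thus $|y(\bu)|\le C\eta$, and $|b_f(\bu)|\le C\eta^{1/2}+n^C\varepsilon<1/2$.

\emph{Step 2. For each $v\in\CC$ with $|v|\le n^{1/3}$, there is $\bu_v\in\{0,\pm1\}^{V'}$ with $|x(\bu_v)-v|\le\varepsilon^3$, $\cN(\bu_v)\le2\eta$ and $|\beta_f(\bu_v)|\le1/5$.}

Let $\bu,\bu'$ be independent and uniform in $\{\pm1/2\}^{V'}$. Let $U$ be the subset on which $\cN\le\eta$ and $|\beta_f|\le1/10$. Chebyshev's inequality gives $\Pr(\bu\notin U)\le C\eta^2$. The characteristic function
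\[
\phi(q)=\EE\,\ee^{2\pi\ii\re(qx(\bu))}=\prod_{l\in V'}\cos(\pi\re(qx_l))
\]
satisfies $|\phi(q)|\le\exp(-cn\min(|q|^2,1))$ for $|q|\le\varepsilon^{-5}$. Also $\phi(q)\ge1/2$ for $|q|\le c/\sqrt n$.

The kernel $\mathsf k(v)=\varepsilon^{-8}\exp(-\pi\varepsilon^{-8}|v|^2)$ has Fourier transform $\exp(-\pi\varepsilon^8|q|^2)$. By Fourier inversion,
\[
\EE\,\mathsf k(x(\bu)-v)\le C/n\quad(v\in\CC),\qquad\EE\,\mathsf k(x(\bu-\bu')-v)\ge c/n\quad(|v|\le n^{1/3}).
\]
For the second bound, note that $\phi^2\ge0$ and $\cos(2\pi\re(qv))\ge1/2$ on $|q|\le n^{-2/5}$. The remaining $q$ contribute $O(\exp(-cn^{1/5}))$.

By the first bound, restricting the second expectation to $\bu,\bu'\in U$ loses at most $C\eta^2/n$. So some $\bu,\bu'\in U$ satisfy $\mathsf k(x(\bu-\bu')-v)\ge c/(2n)$. We take $\bu_v=\bu-\bu'$.

\emph{Step 3.} Choose points $0=v_0,v_1,\ldots,v_r=x_i$ on the segment $[0,x_i]$, with consecutive distances at most $\varepsilon^3$. Consider the sequence
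\[
0,\ \bu_{v_0},\ \ldots,\ \bu_{v_r},\ \one_i .
\]
Step 1 applies to every difference of consecutive terms, and $|\beta_f|\le1/5$ at every term. Hence the integer $b_f-\beta_f$ changes by less than $1/2+2/5$ at each step, so it is constant. It vanishes at $0$, and therefore $b_{f\cup\{i\}}=\beta_{f\cup\{i\}}$.
\end{proof}

Let $\Xi(\bx)=|m_d|^2+\frac dk|m_k|^2$ if $\|\mm\|\le2\delta$, and $\Xi(\bx)=0$ otherwise. Put
\[
P_\theta(\bx)=\exp\big(-\theta s\|\bx^{[d]}\|^2+\theta sn\,\Xi(\bx)\big).
\]

\begin{lemma}\label{density}
Let $\varepsilon\le t\le\pi/2$, $\bx\in\cR_t$ and $\theta_0\le\theta\le1$. Let $\mathbf g$ be an independent standard complex Gaussian vector. The density of $F_t(\lambda,\bx)+(\theta^{-1}-1)^{1/2}\mathbf g$ at $\bv\in\CC^n$ is at most
\[
(\theta/\pi)^nP_\theta(\bx)\exp\big(Cn\delta^3+C\sqrt n\|\bv\|\big).
\]
\end{lemma}

\begin{proof}
The vector $G(\bx)$ is standard complex Gaussian, which settles the case $t=\pi/2$. For $t<\pi/2$, we must bound the density of
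\[
\mathbf Y=\cos t\;T(\bx)+(\theta^{-1}-\cos^2t)^{1/2}\mathbf g
\]
at $\mathbf w=\lambda\bx^{[d]}-E_t(\bx)-\bv$. For any $\by$, this density equals
\begin{equation}\label{tilt}
\ee^{-2\re\langle\by,\mathbf w\rangle}\;\EE\,\ee^{2\re\langle\by,\mathbf Y\rangle}\;\tilde p(\mathbf w),
\end{equation}
where $\tilde p$ is the density of $\mathbf Y$ under the law tilted by $\ee^{2\re\langle\by,\mathbf Y\rangle}$. We choose
\[
\by=\theta\lambda\Big(\bx^{[d]}-m_d\one-\frac dkm_k(\bar\bx-\bar m_1\one)\Big).
\]
Then $\langle\by,\one\rangle=0$ and $\|\by\|\le C\sqrt n$. Put $S=\|\bx^{[d]}\|^2-n|m_d|^2$. From $\|\mm\|\le2\delta$ and Lemma~\ref{mean}, we obtain
\begin{align*}
\langle\by,\mathbf w\rangle&=\theta s\big(S-\tfrac dkn|m_k|^2\big)+O(n\delta^3+\sqrt n\|\bv\|),\\
\theta^{-1}\|\by\|^2&=\theta s\big(S-(\tfrac{2d}k-\tfrac{d^2}{k^2})n|m_k|^2\big)+O(n\delta^3),\\
\textstyle\sum y_ix_i&=\theta\lambda nm_k/k+O(n\delta^2).
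\end{align*}
Moreover, the bounds on $m_{2d}$ and $m_0$ show that $\sum\bar y_i^2$ and $\langle\by,\bx\rangle$ are $O(n\delta)$.

Let $h_e=2\cos t\,b_e(\by)/N$. By \eqref{second} and \eqref{fourth}, $\sum h_e^2\le Cn$ and $\sum h_e^4\le C$. Hence $|h_e|\le C$ and $\sum|h_e|^3\le C\sqrt n$. Since $\log\EE\,\ee^{h_e\xi_e}=h_e^2/2+O(|h_e|^3)$, formula \eqref{second} gives
\[
\log\EE\,\ee^{2\re\langle\by,\mathbf Y\rangle}\le\theta^{-1}\|\by\|^2+\frac d{k^2}\theta sn|m_k|^2+Cn\delta^3 .
\]
As $d^2+d=dk$, the product of the first two factors in \eqref{tilt} is at most $P_\theta(\bx)\exp(Cn\delta^3+C\sqrt n\|\bv\|)$.

It remains to show that $\tilde p\le(\theta/\pi)^n\ee^{Cn\delta^3}$. Under the tilted law, the $\xi_e$ are independent, with variances at least $1-C|h_e|$. Let $\phi_e$ be their characteristic functions. Fourier inversion gives $\tilde p\le\pi^{-2n}\int_{\CC^n}J(\bu)\dif\bu$, where
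\[
J(\bu)=\ee^{-(\theta^{-1}-\cos^2t)\|\bu\|^2}\prod_e\big|\phi_e(2\cos t\,b_e(\bu)/N)\big|.
\]
For all real $u$, we have $|\phi_e(u)|^2\le1-(1-C|h_e|)u^2+Cu^4$. Using \eqref{second}, \eqref{fourth} and the Cauchy--Schwarz inequality, we get
\begin{equation}\label{central}
J(\bu)\le\exp\big(-\Theta(\bu)+Cn^{-1/2}\|\bu\|^2+Cn^{-d}\|\bu\|^4\big),
\end{equation}
where
\[
\Theta(\bu)=\theta^{-1}\|\bu\|^2+\cos^2t\,\re\Big(m_2^d\sum_i\bar u_i^2+\frac dnm_2^{d-1}\langle\bu,\bx\rangle^2\Big).
\]
Up to a term of rank at most two and norm $O(\delta)$, this real quadratic form has eigenvalues $\theta^{-1}\pm|m_2|^d\cos^2t$, each $n$ times. So the integral of $J$ over $\|\bu\|^2\le n^{3/2}$ is at most $(\pi\theta)^n\exp(Cn\delta^4+C\sqrt n)$.

The rest of the integral is $O(\exp(-cn^{3/2}))$, as we now check. For a small constant $c_1$, inequality \eqref{central} gives $J(\bu)\le\ee^{-\|\bu\|^2/2}$ on $\|\bu\|^2\le c_1n^d$. If $\cos^2t\le1/2$, that bound holds everywhere.

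Suppose that $\cos^2t>1/2$. The tilted law of $\xi_e$ has density at least $c$ with respect to the original law. Hence
\[
|\phi_e(u)|\le\exp\big(-c\,\EE|u(\xi-\xi')/2\pi|_\ZZ^2\big),
\]
where $\xi,\xi'$ are independent with the original law. For $c_1n^d\le\|\bu\|^2\le\varepsilon^{-3}$, apply Lemma~\ref{dioph} to the vector $(\xi-\xi')\cos t\,\bu/(\pi N)$. This gives $J(\bu)\le\exp(-cn^d)$, on a region of volume $\exp(O(n^2\delta))$. Finally, for $\|\bu\|^2\ge\varepsilon^{-3}$ we use $J(\bu)\le\exp(-\varepsilon^2\|\bu\|^2/2)$.
\end{proof}

\subsection{The Jacobian determinant}
With $h,W$ as in Lemma~\ref{elliptic}, define the deterministic function
\[
B_\kappa(\bx)=\EE\prod_i\big(|z_i+W|^2+|\kappa+\delta^3+h|^2\big).
\]

\begin{lemma}\label{det}
There is an event $\Omega\subset\Omega_0$ of probability at least $1-2\ee^{-n}$ on which
\[
\det(MM^*+\kappa^2)\le\ee^{Cn\delta^3}B_\kappa(\bx)
\]
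for all $t\in[0,\pi/2]$, $\lambda\in\Lambda$, $\bx\in\cR_t$ and $\kappa\in[0,\kappa_0]$.
\end{lemma}

\begin{proof}
Put $\kappa'=\kappa+\delta^3$ and $\cL(A)=\log\det(AA^*+\kappa'^2)$. This function is $\sqrt n\,\delta^{-3}$-Lipschitz in the Hilbert--Schmidt norm. By Lemma~\ref{mean}, it suffices to bound $\cL(Z-X)$.

We first prove concentration, following \cite{GZ00}. The function $\log(u^2+\kappa'^2)$ is a difference of two even, convex, $C\delta^{-3}$-Lipschitz functions. So $\cL$ is a difference of two convex $C\sqrt n\,\delta^{-3}$-Lipschitz functions. The linear map from the variables $\xi_e,g_{i_1\cdots i_k}$ to $X$, with the Hilbert--Schmidt norm on $X$, has norm at most $Cn^{-1/2}$. By Theorem~\ref{conc}, for fixed parameters,
\[
\Pr\big(\cL(Z-X)-\EE\cL(Z-X)\ge n\delta^3\big)\le C\exp(-cn^2\delta^{12})=C\exp(-cn^{8/5}).
\]
On $\Omega_0$, the difference is $n^C$-Lipschitz in $(t,\lambda,\bx,\kappa)$. A union bound over a net of size $\ee^{Cn\log n}$ gives an event $\Omega$ on which it is at most $2n\delta^3$ for all parameters.

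We now estimate the expectation. Write $\widehat A=\left(\begin{smallmatrix}0&A\\-A^*&0\end{smallmatrix}\right)$. Then $\cL(A)=\log\det(\kappa'+\widehat A)$, and $U=(\kappa'+\widehat A)^{-1}$ has norm at most $\delta^{-3}$. The second and third derivatives of $\cL$ in a direction $A'$ are $-\tr(U\widehat{A'})^2$ and $2\tr(U\widehat{A'})^3$.

The coefficient $X_e$ of $\xi_e$ in $X$ satisfies $\|X_e\|_{\rm HS}\le Cn^{-1/2}$, and $\sum\|X_e\|_{\rm HS}^2\le Cn$. Replacing the $\xi_e$ by Gaussians one at a time therefore changes $\EE\cL(Z-X)$ by $O(\sqrt n\,\delta^{-9})$. Passing further from $T$ to $\widetilde T$ adds to $X$ a matrix whose expected squared Hilbert--Schmidt norm is $O(1)$. This changes the expectation by $O(\sqrt n\,\delta^{-3})$.

Differentiating the covariance kernels, we find that the resulting Gaussian matrix satisfies
\[
\EE X_{ij}\bar X_{i'j'}=\delta_{ii'}\delta_{jj'}/n+\cdots,\qquad\EE X_{ij}X_{i'j'}=\varrho\,\delta_{ij'}\delta_{ji'}/n+\cdots,
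\]
where $\varrho=m_2^{d-1}\cos^2t$ has modulus at most $2\delta$. Each omitted term is a bounded multiple of one of the following:
\begin{itemize}
\item $n^{-1}$ times the other pairing of $i,j$ with $i',j'$;
\item $n^{-2}$ times one Kronecker symbol and the entries of $\bx$ or $\bar\bx$ at the two remaining indices;
\item $n^{-3}$ times the entries of $\bx$ or $\bar\bx$ at all four indices.
\end{itemize}
If $\|U_1\|,\|U_2\|\le1$, each such term contributes $O(1)$ to $\EE\tr(U_1XU_2X^*)$ or $\EE\tr(U_1XU_2X)$.

Let $X'$ be the matrix of Lemma~\ref{elliptic} with this $\varrho$. At every point $A$, the expected second derivatives of $\cL$ in the directions $X$ and $X'$ thus differ by $O(\delta^{-6})$. Gaussian interpolation gives $\EE\cL(Z-X)=\EE\cL(Z-X')+O(\delta^{-6})$. By Jensen's inequality and Lemma~\ref{elliptic}, $\EE\cL(Z-X')\le\log(\sqrt2B_\kappa(\bx))$.
\end{proof}

\subsection{Integration over the sphere}
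For $S\subset\Sph$, put
\[
I_{\theta,\kappa}(S)=(\ee\theta)^n\int_SP_\theta B_\kappa\dif\sigma .
\]
Let $S_1=\{\|\mm\|\ge\delta\}$, and let $S_2$ be the set of points that are not $4c_0$-nonresonant. Write $\Psi(u)=u-\log(1+u)\ge0$, and define
\[
\Phi(\theta,\kappa)=\max_{b\ge0}\big[\theta b^2-(b-\kappa)^2-\Psi\big(\theta b^2-a(\theta s)\big)\big].
\]

\begin{lemma}\label{integral}
There are constants $c_0$ and $C_2$ with the following property. Let $\theta_0\le\theta\le1$ and $0\le\kappa\le\kappa_0$, and put
\[
\Phi^*=\min\big(\theta\kappa^2/(1-\theta),\,C_2\kappa\big),
\]
omitting the first entry if $\theta=1$. Then $\Phi\le\Phi^*$, and
\[
I_{\theta,\kappa}(\Sph)\le\ee^{n\Phi+Cn\delta^2},\qquad I_{\theta,\kappa}(S_1)\le\ee^{n\Phi^*-cn\delta^2},\qquad I_{\theta,\kappa}(S_2)\le\ee^{n\Phi^*-cn}.
\]
For each $\eta>0$, there is also $c(\eta)>0$ with $I_{1,\kappa}(\{\dev(\lambda,\cdot)>\eta\})\le\ee^{C_2n\kappa-c(\eta)n}$.
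\end{lemma}

\begin{proof}
Write $a=a(\theta s)$, so that $c\le a\le1-c$. Put $b=|\kappa+\delta^3+h|$ and $\beta=\theta(b^2+|W|^2)$. The function
\[
p(x)=\frac{\theta\big(|\sqrt d\,\lambda x^{d-1}+W|^2+b^2\big)}{\pi(1-a+\beta)}\,\ee^{-\theta s|x|^{2d}-a|x|^2}
\]
is a probability density on $\CC$. This follows in polar coordinates from \eqref{defa} and the identity
\begin{equation}\label{exact}
\int_0^\infty(\theta sd\,u^{d-1}+a)\,\ee^{-\theta su^d-au}\dif u=1 .
\end{equation}

We pass from the sphere to the shell $n-1\le\|\bx\|^2\le n$, whose volume is at least $c(\pi\ee)^n/\sqrt n$. For $\bx$ in the shell, let $\hat\bx=\sqrt n\,\bx/\|\bx\|$. Then $\|\hat\bx^{[d]}\|\ge\|\bx^{[d]}\|$ and $1\le\ee^{a(n-\|\bx\|^2)}$. Rescaling $W$ by the factor $(\|\bx\|/\sqrt n)^{d-1}=1-O(1/n)$ shows that $B_\kappa(\hat\bx)\le CB_\kappa(\bx)$. Writing out the expectation over $h,W$, we obtain
\[
I_{\theta,\kappa}(S)\le n^C\int_{\CC^2}\ee^{n\mathcal E}J(S)\dif A(h)\dif A(W),
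\]
where
\begin{align*}
\mathcal E&=a+\log(1-a+\beta)-|h|^2-|W|^2/(8\delta),\\
J(S)&=\EE_p\big[\ee^{\theta sn\Xi(\hat\bx)};\ n-1\le\|\bx\|^2\le n,\ \hat\bx\in S\big]\le\ee^{Cn\delta^2}.
\end{align*}
Under $\EE_p$, the coordinates of $\bx$ are independent with density $p$.

We have $\Phi\ge-C$, and the first two terms of $\mathcal E$ grow only logarithmically. So we may restrict the integral to $|h|+|W|\le C$. Likewise, the maximum defining $\Phi$ is attained at some $b\le C$. The function $a+\log(1-a+\beta)=\beta-\Psi(\beta-a)$ is $C$-Lipschitz in $\beta\ge0$, and $|h|\ge|b-\kappa|-\delta^3$. Hence
\begin{equation}\label{exponent}
\mathcal E\le\theta b^2-(b-\kappa)^2-\Psi(\theta b^2-a)-|W|^2/(16\delta)+C\delta^3 .
\end{equation}
This proves the bound on $I_{\theta,\kappa}(\Sph)$. For a suitable $C_2$, we also have
\[
\theta b^2-(b-\kappa)^2\le\min\big(\theta\kappa^2/(1-\theta),2b\kappa\big)\le\Phi^*
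\]
in the range of $b$ under consideration. In particular, $\Phi\le\Phi^*$.

Let $c_1$ be a small constant. By \eqref{exponent}, the region $|\theta b^2-a|+|W|\ge c_1$ contributes at most $\ee^{n\Phi^*-cn}$, so we may exclude it. Then $p\ge c$ on the unit disc, and $\EE_p\exp(c|x|^{2d})\le C$. Let $p_0$ be the density obtained for $\theta b^2=a$ and $W=0$. It is rotation invariant, and
\[
\Pr\nolimits_{p_0}(|x|^2>u)=\ee^{-\theta su^d-au}.
\]
The density $p$ is within $O(c_1)$ of $p_0$, in total variation and in each fixed moment. For $\theta=1$ and $c_1$ small in terms of $\eta$, the Dvoretzky--Kiefer--Wolfowitz inequality gives the last assertion of the lemma.

Consider next $S_2$. For $|q|\ge1/2$, we have $\EE_p[|\re(qx)|_\ZZ^2;\,|x|\le1]\ge c$. Apply Hoeffding's inequality on a $1/n$-net of $\{1/2\le|q|\le2\varepsilon^{-5}\}$, which has size $\ee^{o(n)}$. With probability $1-\ee^{-cn}$, the indices with $|x_i|\le1$ then contribute at least $c'n$ to each sum in \eqref{NR}, for all such $q$. For $|q|\le1/2$, their contribution is homogeneous of degree two in $q$. So $\hat\bx$ is $c'$-nonresonant, and we take $c_0=c'/4$.

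Finally, consider $S_1$. By \eqref{exponent}, the region $|W|\ge\delta^{5/4}$ contributes at most $\exp(n\Phi^*-cn\delta^{3/2})$. It is therefore enough to prove $J(S_1)\le\ee^{-cn\delta^2}$ when $|W|\le\delta^{5/4}$.

Let $\phi(x)=(\bar xx^d,x,\ldots,x^{2d})^{\rm T}$ and $\Sigma=\EE_p\phi\phi^*$. Rotating $x$ multiplies each component of $\phi$ by a positive power of the phase. Hence $\EE_p\phi$ and $\EE_p\phi\phi^{\rm T}$ are $O(|W|)$, and
\begin{equation}\label{mgf}
\log\EE_p\,\ee^{2\re\bu^*\phi}\le\bu^*\Sigma\bu+O(\delta^{9/4})\qquad\text{for }\|\bu\|=O(\delta).
\end{equation}
Under $p_0$, the matrix $\Sigma$ is uniformly positive definite, and each of $x^d$ and $x^k$ is orthogonal to all the other components of $\phi$. By \eqref{defa}, \eqref{exact} and integration by parts,
\[
\theta s\,\EE_{p_0}|x|^{2d}=1-a,\qquad\frac dk\theta s\,\EE_{p_0}|x|^{2k}=1-a\int_0^\infty u\,\ee^{-\theta su^d-au}\dif u .
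\]
Both numbers are at most $1-c$. For small $c_1$, it follows that the matrix $\Sigma$ belonging to $p$ satisfies
\begin{equation}\label{stable}
\bv^*\Sigma^{-1}\bv\ge\theta s\big(|v_d|^2+\tfrac dk|v_k|^2\big)+c\|\bv\|^2\qquad(\bv\in\CC^{2d+1}).
\end{equation}

Cover $\{\delta\le\|\bv\|\le2\delta\}$ by $n^C$ balls of radius $\delta^2$. On the shell, each component of $\mm(\hat\bx)$ is $1+O(1/n)$ times that of $\mm(\bx)$. By \eqref{mgf} with $\bu=\Sigma^{-1}\bv$, the probability that $\bx$ lies in the shell and $\mm(\hat\bx)$ lies in the ball with center $\bv$ is at most
\[
\exp(-n\bv^*\Sigma^{-1}\bv+Cn\delta^{9/4}).
\]
By \eqref{stable}, each ball contributes at most $\ee^{-cn\delta^2}$ to $J(S_1)$. On the event $\|\mm(\hat\bx)\|>2\delta$, we have $\Xi=0$. Applying \eqref{mgf} to each real coordinate bounds the contribution of this event by $\ee^{-cn\delta^2}$ as well.
\end{proof}

\section{The measures on projective space}

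For $t\in[\varepsilon,\pi/2]$, the map from $G$ to $F_t(\lambda,\bx)\in\CC^n$ is affine and surjective. Sard's theorem therefore has two consequences. First, for fixed $\lambda$, almost surely $F_t(\lambda,\cdot)$ has no zero in $\PP^{n-1}$ for any such $t$, because $(t,\bx)$ ranges over only $2n-1$ real dimensions. Second, almost surely all zeros of $F_\varepsilon$ in $\CC\times\PP^{n-1}$ are nondegenerate.

Fix $\lambda$ and restrict the forms \eqref{forms} to $\{\lambda\}\times\PP^{n-1}$. Since $\omega_F$ is cohomologous to $\omega$ and $\omega^{n-1}=d^{n-1}\sigma$, the formula
\[
\nu_j=\nu_{j,t,\lambda}=d^{1-n}\,\omega_F^j\wedge\omega^{n-1-j}\qquad(0\le j\le n-1)
\]
defines probability measures.

Put $\omega_1=\ddc(d|\lambda|^2)$. On $\CC\times\PP^{n-1}$, the eigenvalues of $\omega_F$ relative to $\omega+\omega_1$ are the squared singular values of $(\sqrt n/\|F\|)\Pi M$, where $\Pi$ is the orthogonal projection onto $F^\perp$. On a fiber, the column of $M$ corresponding to $\lambda$ is omitted. Comparing with \eqref{rho}, we obtain
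\begin{equation}\label{dominate}
\nu_j\le n\rho_j\,\sigma,\qquad\omega_F^j\wedge(\omega+\omega_1)^{n-j}\le CD\rho_j\dif\sigma\dif A .
\end{equation}

We need a smooth cutoff supported in $\cR_t$. Take the indicator of the $\varepsilon^6/2$-neighborhood of $\Sph\setminus S_2$ in $\CC^n$. Convolve it twice with the uniform law on the ball of radius $\varepsilon^6/8$, and once with a smooth radial probability density on that ball. The resulting function $\chi'$ on $\Sph$ descends to $\PP^{n-1}$. It equals $1$ near $\Sph\setminus S_2$, it is supported on $c_0$-nonresonant vectors, and its first two derivatives are at most $\varepsilon^{-C}$.

Let $\varphi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define
\[
\chi_t=\varphi(\|\mm\|^2/\delta^2)\,\varphi(Q_t/K)\,\chi' .
\]
The derivative of $\chi_t$ in $t$ and its first two derivatives in $\bx$ are bounded by
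\[
w_t=1_{\cR_t}\big(n^C1_{S_1}+\varepsilon^{-C}1_{S_2\cup\{Q_t\ge K\}}\big).
\]
We write $\EE_\Omega$ for the expectation restricted to $\Omega$.

\begin{proposition}\label{master}
The following bounds hold for $\lambda\in\Lambda$, $\varepsilon\le t\le\pi/2$ and $\tau_0n\le j\le n-1$.
\begin{enumerate}
\item[{\rm(1)}] $\EE_\Omega\int w_t\,(1+\sqrt n/\|F\|)\,\rho_j\dif\sigma\le\ee^{-cn\delta^2}$.
\item[{\rm(2)}] For each $\eta>0$ and all large $n$, there are numbers $u_j\ge0$, independent of $\lambda$, with $\sum_ju_j\le\eta n$ and
\[
\EE_\Omega\int_{\cR_t}\big(|\psi-\log r(j/n,s)|-u_j\big)_+\,\rho_j\dif\sigma\le\ee^{-n\delta^2}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\tau=j/n$ and $l=n-j$. For $S\subset\Sph$ and an interval $J$, let
\[
\mathcal M(S,J)=\EE_\Omega\int_{S\cap\cR_t}1_{\{\|F\|^2/n\in J\}}\,\rho_j\dif\sigma .
\]
We first prove two bounds for this quantity.

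Let $\delta^6\le r\le R$, and set
\begin{equation}\label{choice}
\gamma=\tau/r,\qquad\theta=\frac{\gamma}{1+\gamma}\ge\theta_0,\qquad\kappa^2=\frac{1-\tau}\gamma\le\kappa_0^2 .
\end{equation}
When $\|F\|^2/n\in[r,r+r/n]$, we have $(n/\|F\|^2)^j\le r^{-j}\ee^{j+1-\gamma\|F\|^2}$. Lemma~\ref{density} at $\bv=0$ gives $\EE\,\ee^{-\gamma\|F\|^2}\le(\theta/\gamma)^nP_\theta\,\ee^{Cn\delta^3}$. Moreover,
\[
r^{-j}\gamma^{-n}\kappa^{-2l}=\tau^{-j}(1-\tau)^{-l}\le(n+1)\binom nj .
\]
Together with Lemma~\ref{det}, these inequalities yield
\begin{equation}\label{slab}
\mathcal M(S,[r,r+r/n])\le\ee^{-n(1-\tau)+Cn\delta^3}I_{\theta,\kappa}(S).
\end{equation}
For the choice \eqref{choice}, we have $\Phi^*\le\gamma\kappa^2=1-\tau$.

Next let $\delta^3\le\kappa\le1$ and $0<r\le\kappa^2$. We have
\[
\pi^{-n}\int_{\|\bv\|^2\le nr}\Big(\frac n{\|\bv\|^2}\Big)^j\dif\bv=\frac{n^nr^l}{l\,(n-1)!}\le n\ee^nr^l .
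\]
So Lemma~\ref{density} with $\theta=1$ and Lemma~\ref{det} give
\begin{equation}\label{small}
\mathcal M(S,[0,r])\le\ee^{Cn\kappa}(r/\kappa^2)^l\,I_{1,\kappa}(S).
\end{equation}

(1) By Lemma~\ref{crude}, the region $\|F\|^2\ge Rn$ contains $\cR_t\cap\{Q_t\ge K\}$ and contributes at most $\varepsilon^{-C}2^{-n}$. Cover $[\delta^6,R]$ by $O(n\log n)$ intervals as in \eqref{slab}. Below $\delta^6$, use \eqref{small} with $\kappa=\delta^3$ and $r=2^{-i}\delta^6$ for $i\ge0$; the resulting series converges because $l\ge1$. By Lemma~\ref{integral}, the total contributions of $S_1$ and $S_2$ are at most $n^C\ee^{Cn\delta^3-cn\delta^2}$ and $\varepsilon^{-C}\ee^{Cn\delta^3-cn}$, respectively. This proves (1).

(2) Take $\kappa=\max(l/n,\delta^2)$ in \eqref{small}. By Lemma~\ref{integral},
\[
\mathcal M(\Sph,[0,r])\le\ee^{C_3(l+n\delta^2)}(r/\kappa^2)^l\qquad(r\le\kappa^2).
\]
With $A_j=2\log(n/l)+(C_3+2)(1+n\delta^2/l)$, it follows that
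\begin{equation}\label{tail}
\mathcal M(\Sph,[0,\ee^{-A_j-u}])\le\ee^{-2n\delta^2-u}\qquad(u\ge0).
\end{equation}
On $\Omega$, we have $\psi\le C$ on $\cR_t$. Also $|\log r(\tau,s)|\le C+\log(n/l)$ by Lemma~\ref{potential}.

Let $\eta'>0$ be small. For $l\le\eta'n$, inequality \eqref{tail} gives the required bound with $u_j=A_j+\log(n/l)+C$. The sum of these $u_j$ is at most $Cn\eta'\log(1/\eta')+Cn\delta^2\log n$.

For $l>\eta'n$, take $u_j=\eta'$. Now $A_j$ is bounded by a constant $A$ depending on $\eta'$. The regions $\psi\le-A$ and $\psi\ge\log R$ are handled by \eqref{tail} and Lemma~\ref{crude}. For $\ee^{-A}\le r\le R$ and the choice \eqref{choice}, completing the square gives
\[
\Phi-(1-\tau)=-\min_{b\ge0}\Big[(1-\theta)\Big(b-\frac\kappa{1-\theta}\Big)^2+\Psi\big(\theta b^2-a(\theta s)\big)\Big].
\]
This vanishes only if $\theta\kappa^2/(1-\theta)^2=a(\theta s)$. That equation is \eqref{saddle}, so it forces $r=r(\tau,s)$. By compactness, $\Phi-(1-\tau)\le-c(\eta')<0$ whenever $|\log r-\log r(\tau,s)|\ge\eta'/2$. By \eqref{slab} and Lemma~\ref{integral}, the corresponding intervals contribute an amount exponentially small in $n$. Taking $\eta'$ small in terms of $\eta$ completes the proof.
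\end{proof}

We can now show that the cutoff retains almost all the mass, although we have no estimates outside $\cR_t$ when $t<\pi/2$.

\begin{proposition}\label{flux}
For $\lambda\in\Lambda$ and $\tau_0n+1\le j\le n-1$,
\[
\EE_\Omega\int(1-\chi_\varepsilon)\dif\nu_{j,\varepsilon,\lambda}\le\ee^{-cn\delta^2}.
\]
\end{proposition}

\begin{proof}
At $t=\pi/2$, we have $1-\chi_t\le w_t+1_{\{Q_t\ge K\}}$. So the bound with $\pi/2$ in place of $\varepsilon$ follows from \eqref{dominate}, Proposition~\ref{master}(1) and Lemma~\ref{crude}.

Almost surely, $\psi$ is smooth on $[\varepsilon,\pi/2]\times\PP^{n-1}$. Since $\partial_t\omega_F=\ddc\partial_t\psi$, Stokes' theorem gives
\[
\frac{\mathrm d}{\mathrm dt}\int\chi_t\dif\nu_j=\int\partial_t\chi_t\dif\nu_j+j\,d^{1-n}\int\partial_t\psi\;\ddc\chi_t\wedge\omega_F^{j-1}\wedge\omega^{n-1-j}.
\]
On $\Omega$, we have $|\partial_t\psi|\le n^C/\|F\|$. By positivity of $\omega_F$ and \eqref{dominate}, the right side has modulus at most
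\[
n^C\int w_t\big(\rho_j+\rho_{j-1}/\|F\|\big)\dif\sigma .
\]
Integrate over $t\in[\varepsilon,\pi/2]$ and apply Proposition~\ref{master}(1).
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

Let $\mathcal G_\eta$ be the set of nondegenerate eigenpairs $(\lambda,\bx)$ of $N^{-1}\cA_n$ with $|\lambda|^2<s_k$ and $\dev(\lambda,\bx)\le2\eta$.

\begin{proposition}\label{lower}
Let $\eta>0$, and let $f\ge0$ be smooth and compactly supported in $\{0<|\lambda|^2<s_k\}$. Almost surely,
\[
\liminf_{n\to\infty}\frac1D\sum_{(\lambda,\bx)\in\mathcal G_\eta}f(\lambda)\ge\int f\dif\mu_k .
\]
\end{proposition}

\begin{proof}
Choose $\Lambda$ so that its interior contains the support of $f$. Take $t=\varepsilon$, write $\chi=\chi_\varepsilon$, and let $\mathcal Z$ be the zero set of $F_\varepsilon$. Put $j_0=\lceil\tau_0n\rceil+1$.

\emph{Step 1: counting the zeros of $F_\varepsilon$.} Multiply the identity of Theorem~\ref{BM} by $\omega^{n-1-j}$ and sum over $j_0\le j\le n-1$. The right sides telescope to $\omega_F^n-\omega_F^{j_0}\wedge\omega^{n-j_0}$. Test against $\chi f\ge0$. Since $\omega_F^{j_0}\wedge\omega^{n-j_0}$ is a positive measure, we obtain
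\[
\sum_{\mathcal Z}\chi f\ge\sum_{j=j_0}^{n-1}\int\psi\;\omega_F^j\wedge\omega^{n-1-j}\wedge\ddc(\chi f).
\]

The form $\ddc(\chi f)-\chi\,\ddc f$ lies between $\pm C_fw_\varepsilon(\omega+\omega_1)$, where $C_f$ depends only on $f$ and $k$. Also $\ddc f=\frac1{4\pi}\Delta f\dif A$. On $\Omega$, we have $|\psi|\le C(1+\sqrt n/\|F\|)$ on $\cR_\varepsilon$. So \eqref{dominate} and Proposition~\ref{master}(1) give
\[
\frac1D\sum_{\mathcal Z}\chi f\ge\frac1{4\pi}\int\Delta f(\lambda)\,\frac1n\sum_{j=j_0}^{n-1}\int\chi\psi\dif\nu_{j,\varepsilon,\lambda}\dif A-\mathrm{Err}
\]
on $\Omega$, where $\mathrm{Err}\ge0$ and $\EE_\Omega\mathrm{Err}\le\ee^{-cn\delta^2}$.

Apply Proposition~\ref{flux}, and Proposition~\ref{master}(2) with $\tau_0$ in place of $\eta$. They show that $\int\chi\psi\dif\nu_j$ differs from $\log r(j/n,s)$ by at most $u_j$ plus an error of the same kind as $\mathrm{Err}$. By the Borel--Cantelli lemma, almost surely $\Omega$ holds for all large $n$, and the errors, summed over $j$ and integrated over $\Lambda$, tend to zero. The bounds on $r$ in Lemma~\ref{potential} let us pass from the Riemann sums to the integral, and they show that the omitted range $\tau<\tau_0$ costs $O(\tau_0)$. The identity in that lemma then gives, almost surely,
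\begin{equation}\label{count}
\liminf_{n\to\infty}\frac1D\sum_{\mathcal Z}\chi f\ge\int f\dif\mu_k-C_f\tau_0 .
\end{equation}

\emph{Step 2: discarding bad zeros.} Call a point $(\lambda,\bx)$ with $\chi f>0$ \emph{bad} if the least singular value of $M$ is less than $\varepsilon^{1/3}$, or if $\dev(\lambda,\bx)>\eta$. The bad points form an open set $U$.

The quotient of $\Sph$ by unit scalars has volume $(\pi n)^{n-1}/(n-1)!$. At a zero of $F$, the real Jacobian of $F$ is $nd^n|\det M|^2$. Changing variables near each zero gives
\[
|\mathcal Z\cap U|\le CD(\pi\ee)^n\liminf_{u\to0}\frac1{\mathrm{vol}\{\bv:\|\bv\|\le u\}}\int_U1_{\{\|F\|\le u\}}|\det M|^2\dif\sigma\dif A .
\]
Put $\kappa=\delta^3$. We always have $|\det M|^2\le\det(MM^*+\kappa^2)$. At bad points of the first kind, this holds with the extra factor $\varepsilon^{2/3}\kappa^{-2}$. By Fatou's lemma and Lemmas~\ref{density}, \ref{det} and~\ref{integral},
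\[
\EE_\Omega|\mathcal Z\cap U|\le D\,\ee^{Cn\delta^2}\big(\varepsilon^{2/3}+\ee^{-c(\eta)n}\big)\le D\,\ee^{-n\delta/2}.
\]
So \eqref{count} remains true almost surely when the bad zeros are omitted.

\emph{Step 3: passing to $F_0$.} Let $(\lambda,\bx)$ be a zero with $\chi f>0$ that is not bad. Use the chart $(\lambda+\lambda',\bx+\by)$ with $\by\perp\bx$. On $\Omega$, within the unit ball of this chart, the second derivatives of $F_\varepsilon$ are at most $n^C$. The difference $F_0-F_\varepsilon$ and its first derivatives are at most $n^C\varepsilon$. The inverse of the Jacobian matrix of $F_\varepsilon$ at the center has norm at most $\varepsilon^{-1/3}$.

By the inverse function theorem, $F_0$ has a nondegenerate zero within distance $\varepsilon^{1/2}$ of the center, and $F_\varepsilon$ has no other zero within distance $\varepsilon^{2/5}$. So distinct zeros of $F_\varepsilon$ of this kind yield distinct nondegenerate eigenpairs of $N^{-1}\cA_n$. The values of $f$ and $\dev$ change by $o(1)$, uniformly, and hence these eigenpairs belong to $\mathcal G_\eta$. Letting $\tau_0\to0$ along a sequence in \eqref{count} completes the proof.
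\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $\mu^{(n)}$ be the probability measure in the theorem. By Theorem~\ref{HY} and Proposition~\ref{lower}, almost surely
\[
\liminf_{n\to\infty}\int f\dif\mu^{(n)}\ge\int f\dif\mu_k
\]
for every $f$ in a countable uniformly dense family of the test functions in that proposition. The measure $\mu_k$ is concentrated on $\{0<|\lambda|^2<s_k\}$. Hence every vague limit point of $\mu^{(n)}$ dominates $\mu_k$. Such a limit has mass at most one, so it equals $\mu_k$, and the convergence is weak.

For the last assertion, observe that $\cA(H_k(n,p))/\sqrt{p(1-p)}$ has the form $\cA_n$ with $\mathfrak m=\sqrt{p/(1-p)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Apply Proposition~\ref{lower} to a sequence of functions $0\le f\le1$ with $\int f\dif\mu_k\to1$. Together with Theorem~\ref{HY}, this shows that almost surely, for every rational $\eta>0$,
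\[
(1-o(1))D\le|\mathcal G_\eta|\le\sum_\lambda|\VV^\circ_\lambda(\cA_n)|\le\sum_\lambda\am(\lambda,\cA_n)=D .
\]
This proves (2) and the first claim of (1). The second claim of (1) follows from Theorem~\ref{thm1}, because $\mu_k$ has no atoms.
\end{proof}

\end{document}
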